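# THE DISSIPATION ANOMALY FOR THE NAVIER-STOKES EQUATION WITH A FIXED SMOOTH FORCE

Claude

*Autonomous unpublished manuscript*

**Abstract.** We exhibit a real analytic force, depending neither on time nor on the viscosity, for which the three-dimensional Navier-Stokes equation has steady solutions at every small viscosity, with speed bounded above and energy dissipation bounded below uniformly in the viscosity. The domain is a corrugated annular pipe with slip walls, or a torus with a nearly flat metric. In earlier constructions of this kind the force depends on the viscosity. We perturb from flows made of a planar flow and a passive third component, and let the third component act back weakly on the planar flow.

## §1. Introduction

The velocity $u$ of an incompressible fluid of viscosity $\nu$, driven by a force $f$, satisfies
$$\partial_tu+u\cdot\nabla u+\nabla p=-\nu\,\mathrm{curl}\,\mathrm{curl}\,u+f,\qquad \mathrm{div}\,u=0. \tag{1}$$
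Write $U^2$ and $\varepsilon$ for the averages of $|u|^2$ and $\nu|\nabla u|^2$ over space and over long times. The "zeroth law" of turbulence says that if a smooth force is held fixed while $\nu\to0$, then $U$ stays bounded and $\varepsilon$ stays away from zero (see [F]). Doering and Foias [DF] proved the matching upper bound $\varepsilon\le c(\nu U^2+U^3)$ for periodic flows. Laminar solutions can violate the law, so it cannot hold for all solutions. The basic open problem is whether it holds for any. Is there a smooth force, independent of $t$ and $\nu$, with a family of solutions that obeys the law?

In two dimensions the answer is no [AD]. The nearest three-dimensional flows are those that do not depend on one coordinate. They consist of a planar flow and a third component that is carried passively. Montgomery-Smith [M], building on Raugel and Sell [RS], treated thin domains by perturbing from such flows, splitting the velocity into an average and a remainder. We start from the same flows, but use the perturbation to give the third component a slight influence on the other two.

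Here is the mechanism. Let fluid run along a thin annular pipe with corrugations of size $\delta$, and apply a torque whose sign alternates along the pipe. A layer moving at speed $1+v$ picks up a swirl proportional to $1/(1+v)$. If the swirl peaks where the radius of the pipe is decreasing, the centrifugal force brakes the layer in proportion to $(1+v)^{-2}$. Thus faster layers are braked less. Balancing this against a fixed push and the friction between layers suggests
$$\nu v''+\delta\bigl(1-(1+v)^{-2}\bigr)=0,$$
with derivatives taken across the pipe. The solutions oscillate with wavelength of order $\sqrt\nu$ and with an amplitude that need not depend on $\nu$. For them $\nu v'^2$ does not tend to zero.

To be precise, let $(r,\theta,z)$ be cylindrical coordinates, with $z\in\mathbf T=\mathbf R/2\pi\mathbf Z$. With $I_0,I_1$ the modified Bessel functions, put
$$s=z-\delta\,\frac{I_0(2r)}{I_1(2)}\sin2z,\qquad x=\frac{r^2-1}2-\delta\,\frac{rI_1(2r)}{I_1(2)}\cos2z .$$
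Our domain is $\Omega=\{1/2<r<2,\ 0<x<\ell\}$. On its walls we impose Navier's conditions
$$u\cdot n=0,\qquad \bigl((\nabla u+\nabla u^T)n+\alpha u\bigr)_{\tan}=0, \tag{2}$$
where $\alpha\ge0$ is fixed. The case $\alpha=0$ is that of stress-free walls. The force is
$$f=|\nabla s|^2\,\Gamma_0'(s)\,\nabla\theta-\Gamma_0(s)^2r^{-3}\,\nabla r,\qquad \Gamma_0(s)=\cos s+\sin s. \tag{3}$$
Its gradient part may be absorbed into the pressure.

**Theorem 1.** *Let $\alpha\ge0$, let $\delta>0$ be small enough, and let $0<\ell\le e^{-1/\delta}$. Then there are $\nu_0,c_0>0$ with the following property. For every $0<\nu\le\nu_0$, the problem (1), (2), (3) on $\Omega$ has at least $c_0\nu^{-1/2}$ smooth steady solutions with*
$$\sup|u|\le2,\qquad \varepsilon=\frac{\nu}{|\Omega|}\int_\Omega|\nabla u|^2\,dV\ge c_0 .$$
*If $u^\nu$ is any choice of the solutions constructed, then for every open $E\subset\Omega$,*
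$$\liminf_{\nu\to0}\ \nu\int_E|\nabla u^\nu|^2\,dV\ge c_0|E| .$$

The domain and the force are chosen before $\nu$. By the energy identity, $\varepsilon$ differs from the mean power $f\cdot u$ by $O(\nu)$. So these solutions attain the scaling $\varepsilon\sim U^3$ of [DF].

The last assertion shows that the dissipation takes place in the bulk. In fact the walls can be removed, if we allow a little curvature.

**Theorem 2.** *Give $\mathbf T^3$ the metric $r^{-2}dx^2+ds^2+r^2d\theta^2$, where $r=1+\delta\cos2s$. If $\delta>0$ is small enough, then the conclusions of Theorem 1 hold for (1), (3) on this manifold.*

We do not treat the flat torus or no-slip walls. Nor do we claim that our solutions are stable. They have no inertial range, and they do not converge strongly as $\nu\to0$.

Let us compare these theorems with earlier work.

* Bruè and De Lellis [BD] obtained a dissipation anomaly on a finite time interval. Their forces depend on $\nu$ and $t$, and are bounded in Hölder spaces of exponent less than one. Later constructions, also with forces depending on $\nu$, include [BCCDS], [CP] and [L].
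* Johansson and Sorella [JS] made the forces independent of $t$. They still depend on $\nu$, and the time interval is finite.
* The closest result is that of Cheskidov [C]. He obtained the anomaly for long-time averages, using time-periodic forces that depend on $\nu$.

Those constructions use a rough planar flow to mix a passive scalar, and the force sustains the small scales of that flow. Here the force has no small scales. Two classical steady flows also have dissipation independent of $\nu$. They are the Burgers vortex [Bu], which has infinite energy, and the suction layer [DSW], in which fluid passes through the wall. As far as we know, Theorems 1 and 2 are the first examples with a fixed smooth force in a closed system.

Before starting, we fix notation and list our tools. The letter $c$ and the symbol $O(\cdot)$ involve constants that do not depend on $\delta$, $\ell$ or $\nu$. For $F(y,s)=\sum_kF_k(y)e^{iks}$ on $[0,\ell]\times\mathbf T$, let $PF=F_0$ and $QF=F-PF$. For $m=0,1$ put
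$$\|F\|_m=\sum_k(1+|k|)^m\|F_k\|_\infty,\qquad [F]_m=\|F\|_m+\|F_s\|_m+\sqrt\nu\,\|F_y\|_m+\nu\|\nabla^2F\|_m .$$
Each $\|\cdot\|_m$ is a Banach algebra norm. So small functions may be substituted into a convergent power series whose coefficients are analytic in $s$, with the usual bounds.

For functions on $\mathbf R\times\mathbf T$, and a given point $y_0$, we also use
$$\|F\|_*=\bigl\|e^{-|y-y_0|/(2\sqrt\nu)}F\bigr\|_0 .$$
We form $[F]_*$ from it as above. Note that $\|FG\|_*\le\|F\|_0\|G\|_*$.

Write $\Delta_0=\partial_y^2+\partial_s^2$ and $H=\partial_s-\nu\Delta_0$. We need three linear estimates, which are proved in the Appendix. If $PG=0$, then $HF=G$ has a solution with $PF=0$ and with $F_y=0$ at $y=0,\ell$. For it, and for its even periodic extension,
$$[F]_1\le c\|G\|_1,\qquad [F]_*\le c\|G\|_* . \tag{4}$$
The second estimate holds for every bounded solution on $\mathbf R\times\mathbf T$ with $PF=0$. Next, the solution of $v-\nu v''=G(y)$ with $v'=0$ at $y=0,\ell$ satisfies
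$$[v]_1\le c\|G\|_\infty . \tag{5}$$
Finally, $H\Delta_0\xi=\partial_yQG_1+\partial_sG_2+\partial_sG_3$ has a solution with $P\xi=0$ and with $\xi=\xi_{yy}=0$ at $y=0,\ell$, and
$$[\xi_y]_1+[\xi_s]_1\le c\bigl(\|G_1\|_1+\|G_2\|_1+\ell\,\|\partial_sG_3\|_1\bigr). \tag{6}$$
We also use the Leray-Schauder degree [D], and elliptic regularity for the Stokes system [ADN].

## Navier-Stokes for Flows Independent of $\theta$

We begin with Theorem 2. So that the work can be used again, we allow any metric
$$r^{-2}h^{-1}dx^2+h^{-1}ds^2+r^2d\theta^2\quad\hbox{on}\quad[0,\ell]\times\mathbf T^2 .$$
Here $r$ and $h=|\nabla s|^2$ are real analytic functions of $(x,s,\delta)$ near $x=\delta=0$, of period $\pi$ in $s$, such that
$$h=1\ \hbox{ and }\ r_s=0\ \hbox{ if }\delta=0,\qquad r(0,s)=1+\delta\cos2s+O(\delta^2). \tag{7}$$
In this section the boundary conditions are $u\cdot n=0$ and $\mathrm{curl}\,u\times n=0$.

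We shall choose small numbers $\rho$, $\eta$ and $\delta$, in that order. We always assume $\ell\le e^{-1/\delta}$ and $\sqrt\nu\le\ell^2$. Until the end of Lemma 5, constants do not depend on $\rho$ or $\eta$.

We look for a steady velocity whose associated 1-form is
$$u^\flat=-r^{-2}\psi_s\,dx+\psi_x\,ds+\Gamma\,d\theta ,$$
with $\psi$ and $\Gamma$ functions of $(x,s)$. The volume density is $1/h$, so $u$ is divergence-free. Put
$$\mathcal LF=F_{xx}+(r^{-2}F_s)_s,\qquad \omega=h\mathcal L\psi .$$
Then $du^\flat=h^{-1}\omega\,dx\wedge ds+d\Gamma\wedge d\theta$. We use the identities
$$(u\cdot\nabla u)^\flat=i_u\,du^\flat+\tfrac12d|u|^2,\qquad -(\mathrm{curl}\,\mathrm{curl}\,u)^j=h\,\partial_i\bigl(h^{-1}(du^\flat)^{ij}\bigr).$$
The $\theta$ component of (1) becomes
$$\psi_x\Gamma_s-\psi_s\Gamma_x-\Gamma_0'-\nu r^2\mathcal L\Gamma=0 . \tag{8}$$
The other two components hold, for some pressure, exactly when the form
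$$\beta=\omega\,d\psi+\nu\bigl((r^2\omega)_x\,ds-r^{-2}(r^2\omega)_s\,dx\bigr)+(\Gamma^2-\Gamma_0^2)\,r^{-3}dr \tag{9}$$
is exact. On each wall, $\psi$ must be constant and $\omega=\Gamma_x=0$. When $r=h=1$, this is the planar equation together with a passive scalar $\Gamma$.

Our solutions will oscillate rapidly across the streamlines, so we use the streamlines as coordinates. Label each by its mean position $y\in[0,\ell]$, and write
$$x=y+\xi(y,s),\qquad \frac{d\psi}{dy}=1+v(y),\qquad \Gamma=\Gamma_0(s)+\gamma(y,s),\qquad P\xi=0 .$$
The unknown is $W=(v,\xi,\gamma)$, with norm
$$|||W|||=[v]_1+[\xi_y]_1+[\xi_s]_1+[\gamma]_1 .$$
We require $\xi(y,s+\pi)=\xi(y,s)$ and $\gamma(y,s+\pi)=-\gamma(y,s)$, and also
$$v'=\xi=\xi_{yy}=\gamma_y=0\quad\hbox{at }y=0,\ell . \tag{10}$$
From now on $\partial_s$ is taken at fixed $y$. The exception is that $r_x,r_s,h_x,h_s$ keep their old meaning, and are evaluated at $(y+\xi,s)$. Put
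$$J=1+\xi_y,\quad q=\frac{1+v}J,\quad \sigma=1+r^{-2}\xi_s^2,\quad D_1=J^{-1}\partial_y,\quad D_2=\partial_s-\xi_sD_1 .$$
Then $D_1$ and $D_2$ are the old $\partial_x$ and $\partial_s$, and $D_1\psi=q$, $D_2\psi=-q\xi_s$. Hence
$$\omega=h\bigl(D_1q-D_2(r^{-2}q\xi_s)\bigr).$$
In particular, (10) implies the boundary conditions on $u$.

Equation (8) now reads $S=0$, where
$$S=q\,\partial_s\Gamma-\Gamma_0'-\nu r^2\bigl(D_1^2+D_2\,r^{-2}D_2\bigr)\Gamma .$$
The term $\omega\,d\psi$ in (9) contains $q_y$, which is large. We remove this by subtracting $dK$, where $K=\frac12h(\sigma q^2-1)$. Indeed $(1+v)\omega=\partial_yK+M$, with
$$M=-h(1+v)\,\partial_s(r^{-2}q\xi_s)+hq^2\xi_s\,\partial_y(r^{-2}\xi_s)-\tfrac12q^2\,\partial_y(h\sigma)+\tfrac12\partial_yh .$$
Therefore $\beta-dK=B\,dy-A\,ds$, where
$$\begin{aligned}
A&=\partial_sK-\nu\bigl(D_1(r^2\omega)-\xi_sr^{-2}D_2(r^2\omega)\bigr)-(\Gamma^2-\Gamma_0^2)r^{-3}(r_s+r_x\xi_s),\\
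B&=M-\nu Jr^{-2}D_2(r^2\omega)+Z,\qquad\quad Z=(\Gamma^2-\Gamma_0^2)\,r^{-3}r_xJ .
\end{aligned}$$
The form $\beta$ is exact if and only if $PA=0$ and $\partial_yA+\partial_sB=0$.

Call the *jet* of $W$ the list consisting of $\xi$ and of $F,\ F_s,\ \sqrt\nu F_y,\ \nu\nabla^2F$, for $F=v,\xi_y,\xi_s,\gamma$. Each entry has $\|\cdot\|_1$ norm at most $|||W|||$. Each viscous term contains either one second derivative of an $F$, or at most two first derivatives. So $A$, $B$, $S$ and $\partial_sZ$ are analytic functions of the jet and of $\delta,y,\sqrt\nu$, with coefficients analytic in $s$. Define $N_1,N_2,N_3$ by
$$A=-H\xi_y-\nu v''+N_1,\qquad B=-H\xi_s+N_2+Z,\qquad S=H\gamma+(v-\xi_y)\Gamma_0'-N_3 .$$
The system to be solved is
$$\begin{aligned}
\nu v''&=PN_1, &&\text{(11a)}\\
H\Delta_0\xi&=\partial_yQN_1+\partial_sN_2+\partial_sZ, &&\text{(11b)}\\
H\gamma&=(\xi_y-v)\Gamma_0'+N_3 . &&\text{(11c)}
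\end{aligned}$$
The functions $N_1,N_2,Z$ have period $\pi$ in $s$. The right side of (11c) changes sign under $s\mapsto s+\pi$, and so has mean zero.

Set $\delta=y=\sqrt\nu=0$, treating the entries of the jet as independent variables. By (7), the terms we have displayed are then exactly the linear parts of $A$, $B-Z$ and $S$. So for $W,W'$ in the ball of radius $\rho$,
$$\|N_j(W)-N_j(W')\|_1\le c\rho\,|||W-W'|||,\qquad \|N_j(0)\|_1\le c\sqrt\nu . \tag{12}$$
On the same ball $\partial_sZ$ has Lipschitz constant at most $c$, and it vanishes at $W=0$.

We also need the leading part of the viscous terms. Count $\partial_y\xi_s$ as $\partial_s\xi_y$. Any viscous term in which fewer than two $y$ derivatives fall on $v,\xi_y,\gamma$ is $O(\sqrt\nu)$ in $\|\cdot\|_0$. For example, $\nu\|F_{ys}\|_0\le\nu\|F_y\|_1\le\sqrt\nu\,[F]_1$. So in the viscous terms we may treat $r,h,\xi_s$ as constants and replace $D_2$ by $-\xi_sD_1$. Up to errors $O(\sqrt\nu)$ in $\|\cdot\|_0$, this gives
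$$\begin{aligned}
N_1&=\partial_sK+\xi_{ys}-\nu\bigl(r^2h\sigma^2D_1^2q-v''+\xi_{yyy}\bigr)-(\Gamma^2-\Gamma_0^2)r^{-3}(r_s+r_x\xi_s),\\
N_3&=\gamma_s+(v-\xi_y+1)\Gamma_0'-q\,\partial_s\Gamma+\nu\bigl(r^2\sigma D_1^2\gamma-\gamma_{yy}\bigr).
\end{aligned} \tag{13}$$

We now reduce (11) to an equation for $v$ alone. Let $g(v)=1-(1+v)^{-2}$, and let $X$ be the space of $C^1$ functions on $[0,\ell]$ whose derivative vanishes at both ends.

**Lemma 3.** *Let $\tilde v\in X$ with $\|\tilde v\|_\infty\le5\eta$, and let $0\le\lambda\le1$. There is a unique $W$ in the ball of radius $\rho$ that satisfies (10), (11b), (11c) and*
$$v-\nu v''=\tilde v+(1-\lambda)\delta g(\tilde v)-\lambda PN_1 .$$
*It satisfies $|||W|||\le c\eta$. The map $(\tilde v,\lambda)\mapsto\Phi_\lambda(\tilde v)=v$ is continuous and compact into $X$.*

Proof: Given $W$, evaluate $N_j$ and $Z$ at $W$. Find a new $v$ by (5) and a new $\xi$ by (6), with $G_3=Z$. Then find a new $\gamma$ by (4), using the new $v$ and $\xi$ in the term $(\xi_y-v)\Gamma_0'$.

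By (12), this map has Lipschitz constant at most $c(\rho+\ell)\le1/2$. It sends $0$ to a point of norm at most $c\eta\le\rho/2$. So it has a unique fixed point, which depends continuously on the parameters. Compactness follows from the bound on $v''$. Q.E.D.

If $v=\Phi_\lambda(v)$, then
$$\nu v''=-(1-\lambda)\delta g(v)+\lambda PN_1 . \tag{14}$$
Thus fixed points of $\Phi_1$ solve (11). We extend $v$, $\xi_y$, $\gamma$, $N_1$ and $N_3$ to all $y\in\mathbf R$ by even reflection in the walls. By (10), the extensions of $v$, $\xi_y$ and $\gamma$ have bounded second derivatives.

**Lemma 4.** *If $v=\Phi_\lambda(v)$, then*
$$[\xi_y]_1+[\xi_s]_1\le c\delta,\qquad \|\nu v''+\delta g(v)\|_\infty\le c\delta^2 .$$

Proof: At the point $(v,0,\gamma)$ we have $q=1+v$ and $\omega=hv'$. Hence there
$$\begin{aligned}
N_1&=\tfrac12h_s(q^2-1)+\nu v''-\nu\,\partial_y(r^2hv')-(\Gamma^2-\Gamma_0^2)r^{-3}r_s,\\
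N_2&=-\tfrac12h_x(q^2-1)-\nu r^{-2}(r^2h)_s\,v' .
\end{aligned}$$
By (7), both are $O(\delta)$ in $\|\cdot\|_1$. So (12) gives
$$\|N_1(W)\|_1+\|N_2(W)\|_1\le c\delta+c\rho\bigl([\xi_y]_1+[\xi_s]_1\bigr).$$
Now (6) gives the first assertion. It follows that $N_1=O(\delta)$, so that $\nu v''=O(\delta)$ by (14). Also $\nu\|v'\|_\infty^2\le2\nu\|v\|_\infty\|v''\|_\infty\le c\delta$.

Next we find the swirl. Let $\gamma_*=\Gamma_0/(1+v)-\Gamma_0$ and $W_*=(v,0,\gamma_*)$. The inviscid terms of $S(W_*)$ cancel, and the viscous term is $O(\delta)$ by the bounds just obtained. Since
$$H(\gamma-\gamma_*)=\xi_y\Gamma_0'+N_3(W)-N_3(W_*)-S(W_*),$$
(4) and (12) give $[\gamma-\gamma_*]_1\le c\delta$.

Now take the mean of $N_1$ in (13). The first two terms have mean zero. For the last term we use the thinness of the domain: since $\xi_s$ vanishes at $y=0$, we have $|\xi_s|\le\ell\|\xi_{ys}\|_0\le c\delta^2$. Also $r_s=-2\delta\sin2s+O(\delta^2)$ and $\Gamma_0^2=1+\sin2s$. Therefore
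$$P\bigl((\Gamma^2-\Gamma_0^2)r^{-3}(r_s+r_x\xi_s)\bigr)=\bigl((1+v)^{-2}-1\bigr)P\bigl(-2\delta\,\Gamma_0^2\sin2s\bigr)+O(\delta^2)=\delta g(v)+O(\delta^2).$$

In the viscous term, $\nu D_1^2q=O(\delta)$ and $r^2h\sigma^2=1+O(\delta)$, so this factor may be replaced by $1$. Expand $\nu D_1^2q$ in powers of $\xi$. The term of order zero is $\nu v''$. The linear term has coefficients independent of $s$, and so has mean zero, as does $\nu\xi_{yyy}$. The remainder is at most $c[\xi_y]_1^2\le c\delta^2$.

Hence $PN_1=-\delta g(v)+O(\delta^2)$, and (14) finishes the proof. Q.E.D.

Lemma 4 is not enough by itself. The function $v$ will make about $\nu^{-1/2}$ oscillations, and an error of relative size $\delta$ in each could destroy the amplitude. What saves us is that the equations are nearly symmetric under reflection in any streamline.

**Lemma 5.** *If $v=\Phi_\lambda(v)$ and $v'(y_0)=0$, then for all $d\ge0$,*
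$$|v(y_0+d)-v(y_0-d)|\le c\sqrt\nu\,e^{d/(2\sqrt\nu)} .$$

Proof: Write $F^\sharp(y,s)=F(y,s)-F(2y_0-y,s)$. By the mean value theorem,
$$\|F^\sharp\|_*\le c\sqrt\nu\,\|F_y\|_0 . \tag{15}$$
Let $\mathcal E=[v^\sharp]_*+[\xi_y^\sharp]_*+[\gamma^\sharp]_*$, which is finite.

The right sides of (13) depend on two groups of variables. The first consists of $y,\xi,\xi_s,\xi_{ss}$, restricted to $[0,\ell]$ and then extended evenly. Their $y$ derivatives are bounded in $\|\cdot\|_0$, so (15) applies to them.

The second consists of $F,\ F_s,\ \sqrt\nu F_y,\ \nu F_{yy}$ for $F=v,\xi_y,\gamma$. The partial derivatives of (13) with respect to these are $O(\rho)$ in $\|\cdot\|_0$, as they vanish when $\delta$ and all the variables are zero. Moreover the first derivatives $F_y$ occur only in products of two. So (13) is unchanged by a reflection of $y$, and in particular it holds for the even extensions.

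We compare (13) with its reflection in $y_0$, changing one group of variables at a time. This gives
$$\|N_1^\sharp\|_*+\|N_3^\sharp\|_*\le c\rho\,\mathcal E+c\sqrt\nu . \tag{16}$$

Now we go through the three equations. Let $\Pi=H\xi_y-QN_1$. By (11b),
$$\Pi_y=\partial_sN_2+\partial_sZ-H\xi_{ss}\quad\hbox{on }(0,\ell),$$
which is bounded in $\|\cdot\|_0$. So $\|\Pi^\sharp\|_*\le c\sqrt\nu$ by (15). Since $H$ commutes with reflections, (4) and (16) give
$$[\xi_y^\sharp]_*\le c\rho\,\mathcal E+c\sqrt\nu .$$

By (14) and (16), the same bound holds for $\nu\|(v^\sharp)''\|_*$. Both $v^\sharp$ and its derivative vanish at $y_0$, because $v'(y_0)=0$. Integrating twice from $y_0$ gives the same bound for $[v^\sharp]_*$.

Finally (11c), (4) and (16) give it for $[\gamma^\sharp]_*$. Thus $\mathcal E\le c\rho\,\mathcal E+c\sqrt\nu$, and so $\mathcal E\le c\sqrt\nu$. Q.E.D.

We now fix $\rho$ and $\eta$, and allow constants to depend on them. Put
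$$\tau=y\sqrt{\delta/\nu},\qquad L=\ell\sqrt{\delta/\nu},$$
and use a dot for $d/d\tau$. By Lemma 4, every fixed point of $\Phi_\lambda$ satisfies
$$\ddot v+g(v)=O(\delta). \tag{17}$$

Let $\phi_a$ solve $\ddot\phi+g(\phi)=0$ with $\phi(0)=a$ and $\dot\phi(0)=0$, and let $T(a)$ be its half period. The potential is $\phi^2/(1+\phi)$. Substituting $w=\phi/\sqrt{1+\phi}$ in the integral for the period gives, with $b=a/\sqrt{1+a}$,
$$T(a)=\frac1{\sqrt2}\int_{-\pi/2}^{\pi/2}\frac{2+b^2\sin^2\varphi}{\sqrt{4+b^2\sin^2\varphi}}\,d\varphi .$$
So $T(0+)=\pi/\sqrt2$, and $T'(a)>0$ for $a>0$. Theorem 2 will follow quickly from the next lemma.

**Lemma 6.** *Let $n$ be an integer with $T(3\eta/2)\le L/n\le T(5\eta/2)$. Then $\Phi_1$ has a fixed point $v$ with exactly $n$ zeros in $[0,L]$, and with $a=v(0)\in(\eta,3\eta)$. On each of its $n$ intervals of monotonicity, $v$ is within $O(\delta)$ in $C^1$ of a half oscillation of $\phi_a$.*

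Proof: Let $\mathcal O$ be the set of $v\in X$ with exactly $n$ zeros, for which
$$\eta<v(0)<3\eta,\qquad \eta^2/4<v^2+\dot v^2<25\eta^2\quad\hbox{on }[0,L].$$
The last condition makes all zeros simple and interior, even on $\overline{\mathcal O}$. So $\mathcal O$ is bounded and open, and functions in $\overline{\mathcal O}$ also have exactly $n$ zeros. Suppose that $v\in\overline{\mathcal O}$ is a fixed point of some $\Phi_\lambda$, and put $a=v(0)$. We show that $v\in\mathcal O$.

Let $\tau_j$ be a critical point of $v$, and suppose that $a_j=v(\tau_j)$ satisfies $\eta/2\le|a_j|\le4\eta$. By (17), for $|\tau-\tau_j|\le3$, the functions $v(\tau)$ and $\phi_{a_j}(\tau-\tau_j)$ differ by $O(\delta)$, together with two derivatives. Note that $T(a_j)$ is close to $\pi/\sqrt2$, so that $T(a_j)<3<2T(a_j)$.

Hence $v$ has exactly one critical point $\tau_{j+1}$ in $(\tau_j,\tau_j+3]$. It lies at distance $T(a_j)+O(\delta)$ from $\tau_j$, and there is exactly one zero in between. The value $a_{j+1}$ is the minimum of $v$ on this interval if $a_j>0$, and the maximum if $a_j<0$. The same holds to the left of $\tau_j$. Comparing the two extreme values by Lemma 5, we get
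$$|a_{j+1}-a_{j-1}|\le c\sqrt\nu\,e^{3/(2\sqrt\delta)} .$$

Start from $\tau_0=0$. It takes at most $L$ steps to reach $L$. So the total drift of the maxima, or of the minima, is at most
$$cL\sqrt\nu\,e^{3/(2\sqrt\delta)}=c\,\ell\sqrt\delta\,e^{3/(2\sqrt\delta)}\le\delta .$$
By induction, every $a_j$ is within $O(\delta)$ of one of the two turning values of $\phi_a$. This justifies our supposition about $a_j$, and proves the last assertion of the lemma. It also shows that the bounds on $v^2+\dot v^2$ hold strictly.

Since $\dot v(L)=0$ and $v$ has $n$ zeros, $L=\tau_n$. Thus $L/n=T(a)+O(\delta)$. As $T$ is strictly increasing, this forces $\eta<a<3\eta$ when $\delta$ is small. So $v\in\mathcal O$.

It follows that $\deg(I-\Phi_\lambda,\mathcal O,0)$ does not depend on $\lambda$. For $\lambda=0$, the fixed points solve $\ddot v+g(v)=0$. The only one in $\mathcal O$ is $\phi_a$ with $T(a)=L/n$.

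This fixed point is nondegenerate. Indeed, a solution of the linearized equation whose derivative vanishes at $0$ is a multiple of $\partial_a\phi_a$. Differentiating $\dot\phi_a(nT(a))=0$ with respect to $a$ gives
$$\partial_a\dot\phi_a(L)=-nT'(a)\,\ddot\phi_a(L)\ne0 .$$
So the degree is $\pm1$, and $\Phi_1$ has a fixed point in $\mathcal O$. Q.E.D.

Proof of Theorem 2: Lemma 6 gives a solution of (11) for each of at least $c^{-1}L$ integers $n$. These solutions are distinct, because $v$ is determined by the streamlines of $u$. The map $(y,s)\mapsto(y+\xi,s)$ is a bi-Lipschitz change of variables, with bounded derivatives up to order three. So $u$ has bounded second derivatives, and it solves (1) with a Lipschitz pressure. Also
$$|u|^2=h\sigma q^2+r^{-2}\Gamma^2\le3+O(\eta)\le4 .$$

For the dissipation, we have $2|\nabla u|^2\ge|\mathrm{curl}\,u|^2\ge r^2\omega^2$. By Lemma 4,
$$\sqrt\nu\,\omega=\sqrt\nu\,v'+O(\delta)=\sqrt\delta\,\bigl(\dot v+O(\sqrt\delta)\bigr).$$
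By Lemma 6, the mean of $\dot v^2$ over each interval of monotonicity is at least $c^{-1}$. Hence $\varepsilon\ge c^{-1}\delta$.

The same bound holds in the limit on any segment $\{s,\theta\hbox{ constant}\}$, since these intervals have length $O(\sqrt{\nu/\delta})$. Fatou's lemma then gives the assertion about open sets.

So far the metric has been general. Now take $h=1$, $r=1+\delta\cos2s$ and $\ell=\pi/m$, with $m$ a large integer. The metric and the force do not depend on $x$. Reflect the solution repeatedly in the walls, with the $x$ component of $u$ odd, and the other components and the pressure even. By the boundary conditions, the extension still has bounded second derivatives. It has period $2\pi/m$ in $x$, so it solves (1) on $\mathbf T^3$. It is smooth by elliptic regularity. Q.E.D.

## Proof of Theorem 1

We have to check that the pipe has a metric of the kind just considered, and then change the boundary conditions. Constants may now depend on $\alpha$.

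The identities $I_0'=I_1$ and $(tI_1(t))'=tI_0(t)$ give
$$\partial_rx=r\,\partial_zs,\qquad \partial_zx=-r\,\partial_rs .$$
So $\nabla x$ and $\nabla s$ are orthogonal, and $|\nabla x|=r|\nabla s|$. For small $\delta$, then, $(x,s,\theta)$ are coordinates on $\Omega$. In them the Euclidean metric has the required form, with $h=|\nabla s|^2$.

By the implicit function theorem, $r$ and $h$ are analytic in $(x,s,\delta)$. They have period $\pi$ in $s$, since adding $\pi$ to $z$ adds $\pi$ to $s$ and does not change $x$. If $\delta=0$, then $s=z$ and $r=\sqrt{1+2x}$. On $x=0$ we have $r=1+\delta\cos2s+O(\delta^2)$. Thus (7) holds.

If $u$ and $e$ are tangent to a wall, then
$$e\cdot(\nabla u+\nabla u^T)n=du^\flat(n,e)-2\,u\cdot\nabla_en .$$
The walls are surfaces of revolution, so their principal directions are those of $s$ and $\theta$. Hence the second condition in (2) has the form
$$q_y=\alpha_1Jq,\qquad \gamma_y=\alpha_2J\Gamma .$$
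Here $\alpha_1$ and $\alpha_2$ are analytic functions of $s$ on each wall, of period $\pi$, with bounds independent of $\delta$ and $\ell$. The first equation says $Jv'/(1+v)-\xi_{yy}=\alpha_1J^2$. Taking its mean, we see that (10) must be replaced by $\xi=0$ and
$$v'=(1+v)P(\alpha_1J^2),\qquad \xi_{yy}=JP(\alpha_1J^2)-\alpha_1J^2,\qquad \gamma_y=\alpha_2J\Gamma . \tag{18}$$

We show that this change makes a difference of only $O(\sqrt\nu)$. Let $W$ satisfy (10) and $|||W|||\le\rho$, and evaluate the right sides of (18) at $W$. On each wall this gives three functions of $s$, with the same symmetries as $v$, $\xi$ and $\gamma$. The Fourier coefficients $d_k$ of each satisfy $\sum(1+|k|)^2|d_k|\le c$, and they are Lipschitz functions of $W$ in this norm.

Let $\chi$ be a smooth cutoff, equal to $1$ near $0$ and vanishing on $[1,\infty)$. Put $\Lambda_k=|k|+\nu^{-1/2}$. Define a correction $W^b$, whose $k$th coefficient near $y=0$ is
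$$d_k\,y\,\chi(\Lambda_ky)\quad\hbox{for }v\hbox{ and }\gamma,\qquad\quad \tfrac12d_k\,y^2\chi(\Lambda_ky)\quad\hbox{for }\xi .$$
Do the same near $y=\ell$, with $y-\ell$ in place of $y$ and with the cutoff $\chi(\Lambda_k(\ell-y))$. The correction does not alter the wall values of $v$, $\xi$, $\xi_y$ or $\gamma$. So $W+W^b$ satisfies (18).

For each of $F=v^b,\xi^b_y,\xi^b_s,\gamma^b$ we have $|F_k^{(j)}|\le c|d_k|\Lambda_k^{j-1}$ for $j=0,1,2$. Hence
$$|||W^b|||\le c\sum_k|d_k|\Bigl(\frac{1+|k|}{\Lambda_k}+\sqrt\nu+\nu\Lambda_k\Bigr)\le c\sqrt\nu .$$
In the same way, the map $W\mapsto W^b$ has Lipschitz constant at most $c\sqrt\nu$.

Now write (11) for $W+W^b$, and move the linear terms in $W^b$ into the $N_j$. We obtain a system of the form (11) for $W$, with the boundary conditions (10). The new $N_j$ and $\partial_sZ$ differ from the old ones by $O(\sqrt\nu)$ in $\|\cdot\|_1$, and they satisfy the same Lipschitz bounds. So (12) and (13) still hold. Every step of Lemmas 3 to 6 allowed for errors of this size, so those lemmas apply without change.

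The correction alters $|u|$ and $\sqrt\nu\,\omega$ by only $O(\sqrt\nu)$. Hence the bounds on the speed and the dissipation follow as in the proof of Theorem 2. Smoothness up to the walls follows from elliptic regularity for the Stokes system with the conditions (2). Q.E.D.

## Appendix: the Linear Estimates

These estimates are elementary, because each Fourier mode satisfies an ordinary differential equation.

**Lemma 7.** *The estimates (4), (5) and (6) hold, with constants independent of $\ell$ and of $0<\nu\le1$.*

Proof: For (4), extend $G$ evenly to a function of period $2\ell$ in $y$. On the mode $k\ne0$, we have $H=\nu(\mu^2-\partial_y^2)$, where $\mu^2=k^2+ik/\nu$. Take the root with positive real part. Then
$$\mathrm{Re}\,\mu\ge|\mu|/\sqrt2,\qquad \nu|\mu|^2\ge\max\{|k|,\nu k^2\}\ge1 .$$
The only bounded solution is
$$F_k=(2\nu\mu)^{-1}e^{-\mu|\cdot|}*G_k ,$$
and it is even about both walls. Since $\nu^{-1/2}\le|\mu|$, we have
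$$\int_{\mathbf R}\bigl|e^{-\mu|y|}\bigr|\,e^{|y|/(2\sqrt\nu)}\,dy\le10/|\mu| .$$
So in the supremum norm, with or without the exponential weight,
$$\nu|\mu|^{2-j}\|F_k^{(j)}\|\le c\|G_k\|$$
for $j=0,1$. The equation then gives it for $j=2$. These three bounds control every term of $[F]$, and summing over $k$ gives (4). The same argument, with $\mu=\nu^{-1/2}$, gives (5).

For (6), note that $\partial_sG_3=\partial_y\int_0^y\partial_sG_3\,dy'$. The integral has norm at most $\ell\|\partial_sG_3\|_1$, so we may absorb it into $G_1$. Extend $G_1$ evenly and $G_2$ oddly. Solve
$$\Delta_0\zeta=\partial_yQG_1+\partial_sG_2$$
by convolving the $k$th mode with $-e^{-|k||y|}/(2|k|)$. The $j$th derivative of this kernel is a measure of mass at most $2|k|^{j-2}$, for $j=0,1,2$. Hence
$$\|\nabla\zeta\|_1\le c\bigl(\|G_1\|_1+\|G_2\|_1\bigr).$$
Now solve $H\xi=\zeta$ on the line, and apply the bounds above to $H\nabla\xi=\nabla\zeta$. This gives (6). The function $\xi$ is odd about both walls and has bounded third derivatives, so $\xi=\xi_{yy}=0$ there. Q.E.D.

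## Acknowledgments

Besides [M], this paper draws on several ideas from elsewhere. The balance of friction along a closed streamline is due to Prandtl and Batchelor [Ba]; see [FGLT] for a rigorous use of it. A drive that depends on the transit time around a loop appears in Welander's model of convection [W]. Hall and Lakin [HL] found, by formal asymptotics, centrifugal vortices of short wavelength that change the mean flow at leading order. The use of reversibility in a spatial variable goes back to Kirchgässner [K].

## References

[AD] Alexakis, A.; Doering, C. R. Energy and enstrophy dissipation in steady state 2d turbulence. *Phys. Lett. A* 359 (2006), 652–657.

[ADN] Agmon, S.; Douglis, A.; Nirenberg, L. Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions. II. *Comm. Pure Appl. Math.* 17 (1964), 35–92.

[Ba] Batchelor, G. K. On steady laminar flow with closed streamlines at large Reynolds number. *J. Fluid Mech.* 1 (1956), 177–190.

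[BCCDS] Bruè, E.; Colombo, M.; Crippa, G.; De Lellis, C.; Sorella, M. Onsager critical solutions of the forced Navier-Stokes equations. *Commun. Pure Appl. Anal.* 23 (2024).

[BD] Bruè, E.; De Lellis, C. Anomalous dissipation for the forced 3D Navier-Stokes equations. *Comm. Math. Phys.* 400 (2023), 1507–1533.

[Bu] Burgers, J. M. A mathematical model illustrating the theory of turbulence. *Adv. Appl. Mech.* 1 (1948), 171–199.

[C] Cheskidov, A. Dissipation anomaly and anomalous dissipation in incompressible fluid flows. arXiv:2311.04182.

[CP] Cheskidov, A.; Peng, Q. Anomalous dissipation at Onsager-critical regularity. arXiv:2512.24568.

[D] Deimling, K. *Nonlinear Functional Analysis.* Springer, Berlin, 1985.

[DF] Doering, C. R.; Foias, C. Energy dissipation in body-forced turbulence. *J. Fluid Mech.* 467 (2002), 289–306.

[DSW] Doering, C. R.; Spiegel, E. A.; Worthing, R. A. Energy dissipation in a shear layer with suction. *Phys. Fluids* 12 (2000), 1955–1968.

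[F] Frisch, U. *Turbulence: The Legacy of A. N. Kolmogorov.* Cambridge University Press, 1995.

[FGLT] Fei, M.; Gao, C.; Lin, Z.; Tao, T. Prandtl-Batchelor flows on a disk. *Comm. Math. Phys.* 397 (2023), 1103–1161.

[HL] Hall, P.; Lakin, W. D. The fully nonlinear development of Görtler vortices in growing boundary layers. *Proc. Roy. Soc. London A* 415 (1988), 421–444.

[JS] Johansson, C. J. P.; Sorella, M. Anomalous dissipation via spontaneous stochasticity with a two-dimensional autonomous velocity field. arXiv:2409.03599.

[K] Kirchgässner, K. Wave-solutions of reversible systems and applications. *J. Differential Equations* 45 (1982), 113–127.

[L] Li, C. An annular spiral construction for anomalous dissipation in the forced Navier-Stokes equations. arXiv:2611.29458.

[M] Montgomery-Smith, S. Global regularity of the Navier-Stokes equation on thin three-dimensional domains with periodic boundary conditions. *Electron. J. Differential Equations* 1999, no. 11, 1–19.

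[RS] Raugel, G.; Sell, G. R. Navier-Stokes equations on thin 3D domains. I. Global attractors and global regularity of solutions. *J. Amer. Math. Soc.* 6 (1993), 503–568.

[W] Welander, P. On the oscillatory instability of a differentially heated fluid loop. *J. Fluid Mech.* 29 (1967), 17–30.
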